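# Local Langlands in families for classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split classical group over a $p$-adic field. We prove that, for every prime $\ell\neq p$, the ring of functions on the stack of Langlands parameters over $\overline{\mathbb Z}_\ell$ is the endomorphism ring of the integral Gelfand–Graev representation. This was conjectured by Dat, Helm, Kurinczuk and Moss. It was known for $\mathrm{GL}_n$, and for other families of classical groups only at banal primes. For an arbitrary quasi-split group, we deduce the integral statement from standard conjectures about complex representations.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite with residue field $\mathbb F_q$, and let $\ell\ne p$. Put $\Lambda=\overline{\mathbb Z}_\ell$ and $K=\overline{\mathbb Q}_\ell$, and fix $K\cong\mathbb C$. Let $G$ be a quasi-split connected reductive group over $F$ with Whittaker datum $(U,\psi)$. Let $Z^1(W_F^0,\hat G)$ be the $\Lambda$-scheme of Langlands parameters of [DHKM1]. Put
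$$R_G=\mathcal O(Z^1(W_F^0,\hat G))^{\hat G},\qquad \Gamma_G=\text{c-Ind}_{U(F)}^{G(F)}\psi,\qquad E_G=\mathrm{End}_{\Lambda[G(F)]}(\Gamma_G).$$
Write $R_{G,K}$ and $E_{G,K}$ for the same rings formed over $K$. The local Langlands correspondence should give an isomorphism $\Psi_G:R_{G,K}\to E_{G,K}$. The subrings $R_G$ and $E_G$ record the congruences between parameters and between generic representations.

**Conjecture** (local Langlands in families; the isomorphism in [DHKM2, Conjecture 1.1]). $\Psi_G(R_G)=E_G$.

The best previous results are these.

* Helm [He] and Helm–Moss [HM] proved the conjecture for $\mathrm{GL}_n$.
* Dat–Helm–Kurinczuk–Moss [DHKM2] proved it for symplectic, unitary and odd orthogonal groups when $\ell\nmid M_G$. The integer $M_G$ is divisible by every non-banal prime, so in this range there are no congruences between distinct Bernstein components.
* Fargues–Scholze [FS] constructed a map $R_G\to E_G$ when $\ell\nmid|\pi_1(\hat G)_{\rm tors}|$. Daniels–van Hoften–Kim–Zhang [DHKZ], extending work of Hamann, Bertoloni Meli–Hamann–Nguyen and Peng, identified it with the classical correspondence for unitary and orthogonal groups.
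* Girsch–Kurinczuk [GK] constructed an integral transfer $E_{\mathrm{GL}_N}\to E_G$ for classical $G$. They conjectured that it is surjective for symplectic, unitary and odd orthogonal groups.

**Theorem A.** *Let $G$ be a quasi-split symplectic, special orthogonal or unitary group. Then $\Psi_G(R_G)=E_G$ for every $p$ and every $\ell\neq p$.*

Here $\Psi_G$ comes from the correspondence of Arthur and Mok. As in [DHKM2], we take that correspondence as given. It rests on the twisted weighted fundamental lemma; see [AGIKMS]. Since $\ell$ and $K\cong\mathbb C$ are arbitrary, the isomorphism of [DHKM2] holds over $\mathbb Z[\sqrt q^{\,-1}]$ without inverting $M_G$.

The general result uses two hypotheses about complex representations, stated in §2. Hypothesis (G1) is the local Langlands correspondence for generic representations. Hypothesis (G2) is the Plancherel formula predicted by Hiraga–Ichino–Ikeda and Langlands.

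**Theorem B.** *Let $G$ be any quasi-split group satisfying (G1) and (G2). If $\Psi_M(R_M)\subset E_M$ for all standard Levi subgroups $M\subseteq G$, then $\Psi_G(R_G)=E_G$. These inclusions hold for every $\ell\ne p$ if the $\Psi_M$ are the Fargues–Scholze maps.*

**Corollary C.** *Over $\Lambda$, the transfer of [GK] is surjective for unitary and odd orthogonal groups, and for $\mathrm{Sp}_{2n}$ if $\ell$ is odd. It is not surjective for $\mathrm{Sp}_{2n}$ ($n\geq1$) if $\ell=2$.*

**Method.** Following Bonnafé–Kessar, Helm [He] uses a symmetrizing form on the Gelfand–Graev algebra of a finite group. He combines it with a description of the integral Bernstein centre of $\mathrm{GL}_n$ by type theory. We use no types. We show that Plancherel measure is an integral linear form on $E_G$, and we compute the mass of each component (§3). We then filter $R_G$ using integral analogues of Hall–Littlewood polynomials. The graded pieces are complete intersections, and the masses show that they are self-dual for the Plancherel forms of Levi subgroups (§4). Hence no larger ring can have integral Plancherel forms.

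## 2. Notation and hypotheses

**Parameters.** The group $W_F^0\subset W_F$ is an extension of
$$\mathcal W=\langle \mathrm{Fr},s\mid \mathrm{Fr}\,s\,\mathrm{Fr}^{-1}=s^q\rangle$$
by wild inertia $P_F$. We use the finite Galois form of ${}^LG$. The parameter schemes are flat with reduced generic fibre [DHKM1].

At a $K$-point $\varphi$, the unipotent part $u$ of $\varphi(s)$ generates a normal subgroup of the Zariski closure of the image. So closed orbits have $u=1$, and invariant functions are determined by their values at such points. At such a point inertia has finite image. Write $C$ for its centralizer, $\mathfrak c=\mathrm{Lie}\,C$, and $x=\varphi(\mathrm{Fr})$.

Replacing $u$ by $u^t$ joins any point to one with $u=1$. Hence the connected components $\mathfrak s$ over $K$ correspond to conjugacy classes of pairs $(\varphi|_{I_F},xC^\circ)$. Choose homogeneous generators of $K[\mathfrak c]^{C^\circ}$, of degrees $d_i$, on which $x$ acts by roots of unity $\epsilon_i$. Put
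$$J(\mathfrak c,x)=\prod_i(q^{d_i}-\epsilon_i),\qquad n(\mathfrak s)=|\pi_0(C)^x|\cdot J(\mathfrak c,x).$$
In each degree the $\epsilon_i$ are stable under inversion, since they come from an automorphism of a root datum. We write $1_{\mathfrak s}$ for the idempotent of $\mathfrak s$, and $a\sim b$ if $a/b\in\Lambda^\times$.

**Gelfand–Graev representations.** We use three known facts.

1. $E_{G,K}$ is the product of the centres of the generic Bernstein components [BH, §4].
2. For a standard parabolic $P=MU_P$, integration over the opposite radical $\bar U_P$ identifies the normalized Jacquet module of $\Gamma_G\otimes K$ with $\Gamma_M\otimes K$ [BH, §2]. This integration maps $\Gamma_G$ onto $\Gamma_M$, as one sees from functions supported on the open cell. So the restriction $E_{G,K}\to E_{M,K}$ maps $E_G$ into $E_M$.
3. The summands of $\Gamma_G$ of bounded depth are finitely generated and projective [DHKM2, §5].

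**Hypotheses.** Fix an additive character of $F$ of level zero. Use the Haar measures attached to Chevalley volume forms, as in [HII] and its correction. Pro-$p$ open subgroups then have volume in $p^{\mathbb Z/2}$, and $dg=d\bar u\,dm\,du$ near $1$.

Let $A_M$ be the split centre of $M$. For a discrete series $\delta$ of $M$, let $d(\delta)$ be its formal degree modulo $A_M$. Let $j_{M'}(\delta)$ be the scalar $J_{P|\bar P}J_{\bar P|P}$ formed from the intertwining operators in a Levi subgroup $M'\supseteq M$.

**(G1)** For every standard Levi $M\subseteq G$ there is a bijection $\delta\mapsto\phi_\delta$ from generic discrete series to classes of bounded discrete parameters $W_F\times \mathrm{SL}_2\to{}^LM$. It is compatible with unramified twists and with conjugation of Levi subgroups. There are isomorphisms $\Psi_M:R_{M,K}\to E_{M,K}$, compatible with restriction to Levi subgroups, such that $\Psi_M(f)$ acts on $\delta$ by $f(\phi_\delta^{\rm ss})$.

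**(G2)** Let $A=Z(\hat M)^{W_F,\circ}$ and $\mathfrak a=\mathrm{Lie}\,A$. Let $S^\natural_\delta$ be the centralizer of $\phi_\delta$ in $\widehat{M/A_M}$. For generic $\delta$, with $\phi_\delta$ acting by the adjoint action,
$$d(\delta)=|\gamma(0,\hat{\mathfrak m}/\mathfrak a)|\,/\,|S_\delta^\natural|,\qquad j_{M'}(\delta)^{-1}=|\gamma(0,\hat{\mathfrak m}'/\hat{\mathfrak m})|.$$

Both hypotheses pass to Levi subgroups.

## 3. The Plancherel form

Harish-Chandra's Plancherel formula [W] reads
$$\beta(1)=\sum_{(M,\mathfrak o)}\frac{m_{\mathfrak o}}{|W_{\mathfrak o}|\,(1-q^{-1})^{\dim A_M}}\int_{\mathfrak o}\mathrm{tr}(\beta\mid i_M^G\delta)\,\frac{d(\delta)}{j_G(\delta)}\,d\delta. \tag{1}$$
The sum is over conjugacy classes of orbits $\mathfrak o$ of discrete series under unitary unramified twists, and $d\delta$ is the invariant probability measure. The group $W_{\mathfrak o}$ is the stabilizer of $\mathfrak o$ in the relative Weyl group of $M$. The integer $m_{\mathfrak o}$ counts the members of $\mathfrak o$ with a given central character on $A_M$.

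Let $y\in E_{G,K}$ be supported on finitely many components. Define $\theta_G(y)$ by the right side of (1), keeping only the generic orbits and replacing the trace by the scalar $y(i_M^G\delta)$.

**Lemma 3.1.** *If $y\in E_G$, then $\theta_G(y)\in\Lambda$.*

*Proof.* By fact 3, $y$ is supported on a summand of $\Gamma_G$ that is also a summand of $\Lambda[G(F)/G_0]^m$, for some open pro-$p$ subgroup $G_0$. Extend $y$ by zero to an $m\times m$ matrix over the Hecke algebra of $G_0$. The sum of its diagonal entries gives a $\Lambda$-valued test function $\beta$ with
$$\mathrm{tr}(\beta\mid\pi)=\mathrm{tr}(y\mid \mathrm{Hom}(\Gamma_G,\pi))$$
for all admissible $\pi$. By fact 2 and uniqueness of Whittaker models, $\mathrm{Hom}(\Gamma_G,i_M^G\delta)$ is a line if $\delta$ is generic and is zero otherwise. Thus $\theta_G(y)=\beta(1)\in\Lambda$. ∎

**Proposition 3.2.** *Assume (G1) and (G2). The form $\theta_G\Psi_G$ is invariant under unramified twisting by $Z(\hat G)^{W_F,\circ}$. For every component $\mathfrak s$,*
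$$\theta_G\Psi_G(1_{\mathfrak s})\sim n(\mathfrak s)^{-1}.$$

*Proof.* Unitary twists preserve Plancherel measure and are Zariski dense. This gives the invariance.

*Step 1: rewriting the measure.* Let $\phi=\phi_\delta$, let $k=\phi(\mathrm{Fr})$, and let $\xi=\phi|_{I_F\times \mathrm{SL}_2}$. Let $C$ centralize $\phi(I_F)$ in $\hat G$. The $\mathrm{SL}_2$ gives a nilpotent $e\in\mathfrak c$, with $C^\circ$-orbit $\mathbb O$, and a semisimple element $h$ that grades $\mathfrak c^e$. Put
$$w_e(k,v)=\frac{\det(1-kv^{h}\mid\mathfrak c^e_{>0})}{\det(1-kv^{h+2}\mid\mathfrak c^e)}.$$
The eigenvalues of $k$ on each $\mathfrak c^e_m$ are unitary and stable under inversion. So $w_e(k,v)>0$ for $0<v<1$. Let $a_0$ be the Artin conductor of $\hat{\mathfrak g}$ as a representation of $I_F$. The definition of the $\gamma$-factor gives
$$\frac{|\gamma(0,\hat{\mathfrak g}/\mathfrak a)|}{(1-q^{-1})^{\dim A}}=q^{(a_0+\dim\mathbb O)/2}\,w_e(k,q^{-1/2})\,|\det(1-k\mid \mathfrak c^e_0/\mathfrak a)|. \tag{2}$$

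Let $A\phi$ be the family of twists of $\phi$, and let $A_\phi\subset A$ be the stabilizer of its $\hat M$-class. Let $m$ be the degree of the isogeny $A\to\widehat{A_M}$. Then $m_{\mathfrak o}=m/|A_\phi|$ and $|S_\delta^\natural|=m\,|Z_{\hat M}(\phi)/A|$. Hence $|S_\delta^\natural|/m_{\mathfrak o}=|N_{\hat M}(A\phi)/A|$. An element of $\hat G$ preserving $A\phi$ normalizes $A$, and so normalizes its centralizer ${}^LM$. Therefore
$$|W_{\mathfrak o}|\,|S^\natural_\delta|/m_{\mathfrak o}=|N_{\hat G}(A\phi)/A|. \tag{3}$$

Choose a maximal compact subgroup $\mathcal K_\xi$ of $Z_{\hat G}(\xi)$ that is normalized by $k$ and contains the compact torus $A_c\subset A$. Every bounded extension of $\xi$ has Frobenius conjugate into $\mathcal X_\xi=k\mathcal K_\xi$. Since $A$ is a maximal torus of $Z_{\hat G}(\phi)$, the coset $A_ck$ is a Cartan coset for its component of $\mathcal X_\xi$. Conversely, every Cartan coset gives a family of discrete parameters for the centralizer of its torus. So by (G1) the generic pairs $(M,\mathfrak o)$ correspond to conjugacy classes of pairs consisting of $\xi$ and a component of $\mathcal X_\xi$.

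The last factor of (2) is the Jacobian in the Weyl integration formula for $\mathcal X_\xi$, and (3) is the order of the Weyl group in that formula. Thus, with probability Haar measures,
$$\theta_G\Psi_G(f)=\sum_\xi q^{(a_0+\dim\mathbb O)/2}\int_{\mathcal X_\xi}f(\phi^{\rm ss})\,w_e(k,q^{-1/2})\,dk .$$

*Step 2: passing to $C^\circ$.* Take $f=1_{\mathfrak s}$, where $\mathfrak s$ corresponds to $xC^\circ$. Let $i$ be the order of the image of $\mathcal K_\xi$ in $\pi_0(C)$. The $C$-orbit of $e$ splits into $|\pi_0(C)|/i$ orbits of $C^\circ$. Each $C^\circ$-coset that meets $\mathcal X_\xi$ meets it in measure $1/i$. Finally, $xC^\circ$ has $|\pi_0(C)|/|\pi_0(C)^x|$ conjugates. Hence
$$\theta_G\Psi_G(1_{\mathfrak s})=\frac{q^{a_0/2}}{|\pi_0(C)^x|}\sum_{\mathbb O}q^{\dim\mathbb O/2}\,I_{\mathbb O}(q^{-1/2}). \tag{4}$$
Here $\mathbb O$ runs over the $x$-stable nilpotent $C^\circ$-orbits, and $I_{\mathbb O}(v)$ is the average of $w_e(k,v)$ over $\mathcal X_\xi\cap xC^\circ$.

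*Step 3: summing over orbits.* The idea of decomposing an equivariant character along nilpotent orbits comes from [KO]. Let $v\in\mathbb G_m$ act on $\mathfrak c$ by $v^2$. For an $x$-stable locally closed union $\Sigma$ of nilpotent orbits, let $\chi(\Sigma)$ be the alternating graded trace of $x$ on the local cohomology $H^*_\Sigma(\mathfrak c,\mathcal O)^{C^\circ}$. The next computation shows that each graded piece is finite dimensional. So $\chi$ is additive, and orbits moved by $x$ contribute nothing.

For one orbit, let $\mathfrak n=\mathfrak c/[\mathfrak c,e]\cong(\mathfrak c^e)^*$. The local cohomology sheaf lies in degree $\dim\mathfrak n$. It is filtered by the equivariant bundles with fibres $\det\mathfrak n\otimes\mathrm{Sym}^j\mathfrak n$. The invariant cohomology of the bundle with fibre $V$ is $H^*(\mathfrak c^e_{>0},V)^{Z_{C^\circ}(\xi)}$.

The element $(v^{-h},v)$ fixes $e$. It acts by $v^{m+2}$ on the part of $\mathfrak n$ dual to $\mathfrak c^e_m$, and by $v^m$ on the factor $(\mathfrak c^e_m)^*$ of the Chevalley–Eilenberg complex. Also $\det(k|\mathfrak n)=\det(x|\mathfrak c)$, because $k$ preserves the symplectic form on $[\mathfrak c,e]$. Therefore
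$$\chi(\mathbb O)=(-1)^{\dim\mathfrak c}\det(x|\mathfrak c)\;v^{2\dim\mathfrak c-\dim\mathbb O}\,I_{\mathbb O}(v).$$

For the whole nilpotent cone, the invariant local cohomology is that of the affine space $\mathfrak c/\!/C^\circ$ at the origin. Its trace is $\pm\prod_i \epsilon_iv^{2d_i}/(1-\epsilon_iv^{2d_i})$. All these series converge for $|v|<1$. At $v=q^{-1/2}$, additivity shows that the sum in (4) is a root of unity times $q^{\dim\mathfrak c}/J(\mathfrak c,x)$. ∎

## 4. An integrality criterion for functions of parameters

Let $H$ be a split connected reductive group over $\Lambda$. Suppose $\mathcal W$ acts on $H$ through a finite quotient and preserves a Borel pair. In this section "Levi" means a standard $\mathcal W$-stable Levi subgroup, possibly the whole group. For a Levi $L_H$, put
$$Z^1(\mathcal W,L_H)=\{(x,\sigma)\in \mathrm{Fr}L_H\times L_Hs: x\sigma x^{-1}=\sigma^q\},$$
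and let $R(L_H)$ be its ring of $L_H$-invariant functions.

**Theorem 4.1.** *Suppose that for each Levi $L_H$ there is a $\Lambda$-linear form $\theta_L:R(L_H)\to\Lambda$ such that*

* *$\theta_L$ is invariant under translation of $x$ by the maximal torus of $Z(L_H)^{\mathcal W}$;*
* *$\theta_L(1_{\mathfrak t})\sim n(\mathfrak t)^{-1}$ for every component $\mathfrak t$ over $K$.*

*Let $f\in R(H)\otimes K$. If $\theta_L(f|_{L_H}\cdot f')\in\Lambda$ for all $L_H$ and all $f'\in R(L_H)$, then $f\in R(H)$.*

The forms $\theta_L$ are used only in Lemmas 4.2 and 4.4 and in §4.5.

### 4.1 The simply connected cover

Let $\mathsf H$ be the simply connected cover of $H_{\rm der}$, with maximal torus $T$ and Weyl group $\Omega$. Let $S$ be the radical of $H$, and put $Z=\ker(\mathsf H\times S\to H)$. Levis $L\subset\mathsf H$ correspond to Levis $L_H\subset H$. Define
$$D=\{(x_S,\sigma_S,z)\in \mathrm{Fr}S\times Ss\times Z: x_S\sigma_Sx_S^{-1}=z\sigma_S^q\},$$
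$$X_L=\{(x,\sigma,d)\in \mathrm{Fr}L\times Ls\times D: x\sigma x^{-1}=z(d)\sigma^q\}.$$
In each equation $z$ stands for its image in the relevant factor. The scheme $D$ is a diagonalizable group. We usually omit $d$ from the notation.

The map $X_L\to Z^1(\mathcal W,L_H)$ is a $Z\times Z$-torsor, so $X_L$ is flat with reduced generic fibre. Put $\mathcal R_L=\mathcal O(X_L)^L$. The diagonalizable group $\Delta=Z\times Z\times S$ acts on it, with $S$ acting by conjugation, and $\mathcal R_L^\Delta=R(L_H)$.

Extend $\theta_L$ to $\mathcal R_L$ by projecting to the $\Delta$-invariants. The extension is $\Lambda$-valued. It is invariant under translation by the torus $D_K^\circ$, which is generated by the coboundaries and by $S^{\mathcal W,\circ}$.

We recall some facts over $K$ from [St2, §§7–8]. A semisimple element of $Ls$ is $L$-conjugate into $Ts$. For $\sigma\in Ts$, the centralizer of $\sigma$ in $\mathsf H$ is connected reductive with maximal torus $T^s$. Its intersection $C_L$ with $L$ is a Levi subgroup of it, hence also connected.

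**Lemma 4.2.** *Let $\mathfrak u$ be the component of $X_{L,K}$ through $(x,\sigma)$, with $\sigma$ semisimple. Then*
$$\theta_L(1_{\mathfrak u})^{-1}\sim|\pi_0(D_K)|\,J(\mathfrak c_L,x).$$

*Proof.* Let $\mathfrak u$ lie over $\mathfrak t$, and let $b$ be the number of components over $\mathfrak t$. They are permuted transitively by $Z\times Z$, so $\theta_L(1_{\mathfrak u})=\theta_L(1_{\mathfrak t})/b$.

Let $(\bar x,\bar\sigma)\in\mathfrak t$ be the image point and $C\subset L_H$ the centralizer of $\bar\sigma$. Put $a=|\pi_0(C)^{\bar x}|$. Then $1/a$ is the proportion of the components of $\bar xC$ that lie in $\mathfrak t$. Let $i$ be the index of $\tilde C=C_L\times S^s$ in the preimage of $C$.

The lifts of $\bar\sigma$ form $|Z|/i$ conjugacy classes. For each class, the lifts of $\bar xC$ fill $i$ cosets of $\tilde C$. Each component of $X_{L,K}$ takes up a proportion $1/a_S$ of one such coset, where $a_S=|\pi_0(S^s)^{\rm Fr}|$. Hence $b/a_S=|Z|/a$.

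For fixed $z$, the possible classes of $\sigma_S$ form a fibre of the isogeny $\mathrm{Fr}-q$ of the coinvariant torus $S_s$. Its degree is $J_S=J(\mathrm{Lie}\,S^s,\mathrm{Fr})$. Each class gives $a_S$ components, so $|\pi_0(D_K)|=|Z|J_Sa_S$. Thus
$$b\,n(\mathfrak t)=b\,a\,J_S\,J(\mathfrak c_L,x)=|\pi_0(D_K)|\,J(\mathfrak c_L,x).\qquad∎$$

### 4.2 Functions of inertia

For an $s$-orbit $\alpha$ of simple roots, let $\omega_\alpha$ be the sum of the corresponding fundamental weights. Let $\chi_\alpha$ be the trace of $Ls$ on the Weyl module of $L$ of highest weight $\omega_\alpha$, with $s$ fixing the highest weight vector.

The ring $\mathcal O(Ls)^L$ is the polynomial ring on the $\chi_\alpha$, with $\chi_\alpha$ inverted when $\alpha$ is not in $L$. Indeed, the twisted characters form a basis over $K$. On $Ts$, the monomials in the $\chi_\alpha$ have as leading terms exactly the $e^\mu$ with $\mu$ an $s$-fixed $L$-dominant weight, each with coefficient $1$. So they form a basis over $\Lambda$.

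Put $Q_L=\mathrm{Spec}\,\mathcal O(Ls)^L$. The map
$$\Phi(\sigma)=\mathrm{Fr}^{-1}z\sigma^q\,\mathrm{Fr}$$
induces an endomorphism of $Q_L\times D$ over $D$. Put
$$B_L=\mathcal O(Q_L\times D)/(\Phi^*\chi_\alpha-\chi_\alpha)_\alpha .$$
If $x=\mathrm{Fr}\,g$, the equation of $X_L$ is $g\sigma g^{-1}=\Phi(\sigma)$. So there is a map $B_L\to\mathcal R_L$.

**Lemma 4.3.** *The ring $B_L$ is finite and flat over $\mathcal O(D)$. The scheme $\mathrm{Spec}\,B_{L,K}$ is a disjoint union of copies of components of $D_K$, one for each component of $X_{L,K}$. On each of them, $\det(d\Phi-1)\sim J(\mathfrak c_L,x)$.*

*Proof.* Give $\chi_\alpha$ the degree $\langle\omega_\alpha,2\rho_L^\vee\rangle$. On $Ts$, the function $\Phi^*e^\mu$ is a unit of $\mathcal O(D)$ times $e^{q\,\mathrm{Fr}\mu}$. For $\alpha$ not in $L$, the relation therefore says that $\chi_{\mathrm{Fr}\alpha}^q$ is a unit of $\mathcal O(D)$ times $\chi_\alpha$. So these $\chi_\alpha^{\pm1}$ are integral over $\mathcal O(D)$. For $\alpha$ in $L$, the relation expresses $\chi_{\mathrm{Fr}\alpha}^q$ by terms of lower degree. Hence $B_L$ is finite. It is a relative complete intersection, hence flat.

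Over $K$, the element $z$ is locally constant. The fixed points in $Q_L$ are the semisimple classes $\sigma$ conjugate to $\Phi(\sigma)$. Since $C_L$ is connected, such a class and a component of $D_K$ determine a component of $X_{L,K}$.

By Luna's slice theorem, $Y\mapsto\exp(Y)\sigma$ identifies the completion of $\mathfrak c_L/\!/C_L$ at $0$ with that of $Q_L$ at $\sigma$. In these coordinates $\Phi$ is $Y\mapsto q\,\mathrm{Ad}(x^{-1})Y$. This gives the determinant. It is nonzero, so the fixed points are reduced. ∎

Thus $B_L\subset\mathcal R_L$. Moreover $B_L\otimes K$ consists of the invariant functions that are constant on each coset $xC_L$, for fixed $d$ and fixed semisimple $\sigma$.

**Lemma 4.4.** *If $a\in B_L\otimes K$ and $\theta_L(aB_L)\subset\Lambda$, then $a\in B_L$.*

*Proof.* We use Tate's theorem on finite flat complete intersections [MR, Appendix]. It gives a free generator $\tau_0$ of the $B_L$-module $\mathrm{Hom}_{\mathcal O(D)}(B_L,\mathcal O(D))$ with $\mathrm{Tr}(b)=\tau_0(\det(d\Phi-1)\,b)$.

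Let $\tau(b)$ be the coefficient of the trivial character in $\tau_0(b)\in\Lambda[X^*(D)]$. Multiplying by characters of $D$ extracts every coefficient of $\tau_0$. So the lemma holds with $\tau$ in place of $\theta_L$.

Both forms are invariant under $D_K^\circ$, so they are determined by their values on the $1_{\mathfrak u}$. Lemmas 4.2 and 4.3 give $\tau(1_{\mathfrak u})\sim\theta_L(1_{\mathfrak u})$. Hence $\theta_L(b)=\tau(cb)$ for a locally constant $c\in B_L\otimes K$ with values in $\Lambda^\times$.

Since $\theta_L(B_L)\subset\Lambda$, we get $c\in B_L$. The element $c$ satisfies a monic polynomial over $\Lambda$ with unit constant term, so $c\in B_L^\times$. The lemma follows. ∎

### 4.3 Leading terms

The Killing form gives an inner product on $X^*(T^s)=X^*(T)_s$. It attaches to each weight $\lambda$ a rational cocharacter $\lambda^\vee$ of $T^s$; we allow fractional powers of the variable $t$ in $\lambda^\vee(t)$.

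Let $\mathcal P$ be the set of $\mathrm{Fr}$-fixed $\lambda$ with $\lambda^\vee$ dominant. For $\lambda\in\mathcal P$, let $L=L_\lambda$ be the centralizer of $\lambda^\vee$. Since $\mathcal W$ permutes the fundamental weights, $\lambda$ is a $\mathrm{Fr}$-fixed element of $X^*(L)_s$. Write $g^{\rm Fr}=\mathrm{Fr}^{-1}g\,\mathrm{Fr}$. We can therefore choose a lift $\tilde\lambda\in X^*(L)$ of $\lambda$ and a character $\kappa\in X^*(L)$ with
$$\tilde\lambda(g^{\rm Fr})/\tilde\lambda(g)=\kappa(s(g))/\kappa(g). \tag{5}$$
By (5), the formula $u_\lambda(\mathrm{Fr}\,g,\,ls)=\tilde\lambda(g)\kappa(l)$ defines a unit of $\mathcal R_L$.

Let $f\in\mathcal R_{\mathsf H}\otimes K$ be nonzero. For each $K$-point $(x,\sigma)$ with $\sigma\in Ts$, let $C$ be the centralizer of $\sigma$ in $\mathsf H$. Consider the $C$-module generated by $c\mapsto f(xc,\sigma)$ under right translation. The *weights of $f$* are the $T^s$-weights of these modules, and $\deg f$ is their largest norm. This is finite, because $f$ extends to a regular function on $\mathrm{Fr}\mathsf H\times\mathsf Hs\times D$. The possible degrees form a discrete set.

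If $\lambda\in\mathcal P$ and $\deg f\le|\lambda|$, define $f_\lambda\in\mathcal R_{L_\lambda}\otimes K$ to be the coefficient of $t^{|\lambda|^2}$ in $f(x\lambda^\vee(t),\sigma)$. By the Cauchy–Schwarz inequality, only the weight $\lambda$ contributes to it.

**Lemma 4.5.** *(a) We have $f_\lambda\in u_\lambda\,(B_{L_\lambda}\otimes K)$.*

*(b) There is $\lambda\in\mathcal P$ with $|\lambda|=\deg f$ and $f_\lambda\ne0$.*

*Proof.* (a) Let $(x,\sigma)\in X_L(K)$ with $\sigma\in Ts$. In the $C$-module above, the subspace on which $\lambda^\vee(t)$ acts by $t^{|\lambda|^2}$ is stable under $C_L$. Its only weight is $\lambda$, so the connected reductive group $C_L$ acts on it by $\tilde\lambda$. Hence $f_\lambda/u_\lambda$ is constant on $xC_L$.

(b) Take $(x,\sigma)$ at which the degree is attained. Change $x$ within $xC$ so that it normalizes $T^s$ and a Borel subgroup of $C$ containing $T^s$. By the Peter–Weyl theorem,
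$$f(xc,\sigma)=\sum_\mu c_\mu\,\mathrm{tr}(xc\mid V_\mu).$$
Here $\mu$ runs over the $x$-fixed dominant weights of $C$, and $x$ fixes the highest weight vector of $V_\mu$. Some $\mu$ with $|\mu|=\deg f$ has $c_\mu\neq0$. The cocharacter $\mu^\vee$ commutes with $x$ and $\sigma$, and $c_\mu$ is the coefficient of $t^{|\mu|^2}$ in $f(x\mu^\vee(t),\sigma)$.

Conjugate by a lift of an element of $\Omega^s$ to make $\mu^\vee$ dominant for $\mathsf H$. This keeps $\sigma$ in $Ts$. Now $\mathrm{Fr}(\mu^\vee)$ is dominant and conjugate to $\mu^\vee$, so the two are equal. Thus $\mu\in\mathcal P$, the point $(x,\sigma)$ lies in $X_{L_\mu}$, and $f_\mu(x,\sigma)=c_\mu$. ∎

### 4.4 Integral functions with a prescribed leading term

The next construction is modelled on the geometric description of Hall–Littlewood polynomials by line bundles on the Springer resolution.

**Lemma 4.6.** *Let $\lambda\in\mathcal P$, $L=L_\lambda$ and $a\in B_L$. There is $P_\lambda[a]\in\mathcal R_{\mathsf H}$ whose weights lie in the convex hull of $\Omega^s\lambda$, and such that $(P_\lambda[a])_\lambda=u_\lambda a$.*

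*Proof. Construction.* Let $P$ be the parabolic with Levi $L$ that contains the negative Borel subgroup. Put $\mathcal B=\mathsf H/P$ and $Y=\mathsf Hs\times D$. Consider the projective morphism
$$\pi:\tilde Y=(\mathsf H\times^PPs)\times D\to Y,$$
whose fibre over $\sigma$ is $\mathcal B^\sigma$. Let $\mathcal L$ be the equivariant line bundle on $\mathcal B$ whose fibre at the base point $o$ is $\tilde\lambda$. The complex $\mathcal E=R\pi_*\mathcal L$ is equivariant. It is perfect, because $\tilde Y$ and $Y$ are smooth over $D$.

The map $\Phi$ lifts to $\tilde\Phi[g,\sigma_0]=[g^{\rm Fr},\Phi(\sigma_0)]$. By (5) there is an equivariant isomorphism $\tilde\Phi^*\mathcal L\to\mathcal L$, given over $[g,ps]$ by $[g^{\rm Fr},v]\mapsto[g,\kappa(p)v]$. Lift $a$ to $\mathcal O(Q_L\times D)$ and view it as a function on $\tilde Y$ through $Ps\to Ls$. Base change, this isomorphism, and multiplication by $a$ give
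$$\Phi^*\mathcal E\to R\pi_*\tilde\Phi^*\mathcal L\to\mathcal E\xrightarrow{\ a\ }\mathcal E .$$

On $X_{\mathsf H}$, write $x=\mathrm{Fr}\,g$. Equivariance gives $g:\mathcal E_\sigma\to\mathcal E_{\Phi(\sigma)}$. Composing, we get an endomorphism $\mathsf x$ of a perfect complex on $X_{\mathsf H}$. Let $P_\lambda[a]$ be its trace. This is an invariant regular function over $\Lambda$.

*Weights.* Take a $K$-point with $\sigma\in Ts$. For $c\in C$, the value $P_\lambda[a](xc,\sigma)$ is the trace of $\mathsf xc$ on the derived fibre $\mathcal E_\sigma$.

The derived fibre of $\pi$ is the derived intersection of the graph of $\sigma$ with the diagonal of $\mathcal B$. Since $\sigma$ is semisimple, $\mathcal B^\sigma$ is smooth and the excess bundle is its tangent bundle. So the homology sheaves of the intersection are the $\bigwedge^iT^*\mathcal B^\sigma$. A $C$-equivariant spectral sequence therefore computes $H^*(\mathcal E_\sigma)$ from the groups
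$$H^j(\mathcal B^\sigma,\textstyle\bigwedge^iT^*\mathcal B^\sigma\otimes\mathcal L).$$

Each component of $\mathcal B^\sigma$ is a $C$-orbit through a point $wo$ with $w\in\Omega^s$. It is the flag variety of $C$ attached to $\mu=w\lambda$. Choose positive roots of $C$ for which $\mu$ is dominant, with half-sum $\rho$. By Bott's theorem, every highest weight in the cohomology of this component has the form
$$\nu=w'\mu+\big(w'(\rho-\Sigma)-\rho\big).$$
Here $w'$ is in the Weyl group of $C$, and $\Sigma$ is a sum of $i$ distinct roots, each pairing positively with $\mu$.

Since $\rho-\Sigma$ is a weight of $V_\rho$, we have $\nu\le\mu$. Equality forces $w'\mu=\mu$ and $\Sigma=\rho-w'^{-1}\rho$. Then $(\mu,\Sigma)=0$, so $i=0$, $w'=1$ and $j=0$.

This proves the claim about the convex hull. It also shows that the restriction map
$$H^*(\mathcal E_\sigma)\to H^0(\mathcal B^\sigma,\mathcal L)$$
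is an isomorphism on weight spaces of norm $|\lambda|$.

*Leading term.* The extremal weights of $H^0(\mathcal B^\sigma,\mathcal L)$ correspond to the $T^s$-fixed points $wo$, and $w\lambda=\lambda$ only when $wo=o$. So the $\lambda$-weight space is a line. Evaluation at $o$ identifies it with $\mathcal L_o$ and kills the other weight spaces. If $(x,\sigma)\in X_L$, then $x$ fixes $o$, and evaluation intertwines $\mathsf x$ with multiplication by $u_\lambda a$. ∎

### 4.5 Proof of Theorem 4.1

Let $\mathcal M$ be the set of $f\in\mathcal R_{\mathsf H}\otimes K$ such that $\theta_L(f|_{X_L}\mathcal R_L)\subset\Lambda$ for all $L$. This is a $\Lambda$-module containing $\mathcal R_{\mathsf H}$. It contains the function in the theorem, because the projection to $\Delta$-invariants is linear over the invariants. It suffices to show that $\mathcal M=\mathcal R_{\mathsf H}$.

Let $f\in\mathcal M$ have degree $r$. For $\lambda\in\mathcal P$ of norm $r$, write $f_\lambda=u_\lambda a_\lambda$ as in Lemma 4.5(a), and put $L=L_\lambda$. Since $\theta_L$ is invariant under $\lambda^\vee$,
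$$\theta_L(a_\lambda b)=\theta_L(f|_{X_L}\,u_\lambda^{-1}b)\in\Lambda\qquad\text{for all }b\in B_L.$$
Lemma 4.4 gives $a_\lambda\in B_L$.

The function $f-\sum_{|\lambda|=r}P_\lambda[a_\lambda]$ lies in $\mathcal M$. Its leading terms of norm $r$ all vanish, because $\lambda$ is the only dominant weight of norm $r$ in the convex hull of $\Omega^s\lambda$. By Lemma 4.5(b) it is zero or has degree less than $r$. Induction on the degree finishes the proof. ∎

## 5. Proof of Theorem B

We use the reduction to tame parameters in [DHKM1, Propositions 1.1 and 1.2, and §3]. It decomposes $Z^1(W_F^0,\hat G)$ into open and closed *pieces*
$$\hat G\times^{H^+}Z^1(\mathcal W,H).$$
Each piece is attached to a parameter $\tilde\varphi$ over $\Lambda$ with finite image. The group $H=Z_{\hat G}(\tilde\varphi(P_F))^\circ$ is split reductive, and $\mathcal W$ acts on it through $\tilde\varphi$, preserving a Borel pair. The group $H^+$ is open in $Z_{\hat G}(\tilde\varphi(P_F))$. A cocycle $\eta$ gives the parameter $\eta\tilde\varphi$. The corresponding factor of $R_G$ is $R(H)^{H^+/H}$.

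The quotient $H^+/H$ is a $p$-group. To see this, let $\vartheta$ be an automorphism of order $p$ of a connected complex reductive group. Its fixed points on the universal cover are connected [St2], so the component group of its fixed points embeds in $H^1(\langle\vartheta\rangle,\pi_1)$. Now induct along a composition series of the finite $p$-group $\tilde\varphi(P_F)$. In particular, averaging over $H^+/H$ is defined over $\Lambda$.

Fix a piece and a Levi $L_H\subset H$. Let $A$ be the maximal torus of $Z(L_H)^{\mathcal W}$. Conjugate by $\hat G(\Lambda)$ so that a generic cocharacter of $A$ is dominant. It commutes with $\tilde\varphi$, so it is then $W_F$-fixed. Hence the centralizer of $A$ in ${}^LG$ is a standard Levi subgroup ${}^LM$ containing the image of $\tilde\varphi$.

We have $Z_{\hat M}(\tilde\varphi(P_F))^\circ=Z_H(A)=L_H$. So $Z^1(\mathcal W,L_H)$ defines a piece for $M$. Let $\mathrm{av}:R(L_H)\to R_M$ be averaging over its finite $p$-group, followed by extension by zero. Put
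$$\theta_L=\theta_M\circ\Psi_M\circ\mathrm{av}.$$

We check the hypotheses of Theorem 4.1. The form $\theta_L$ is $\Lambda$-valued by Lemma 3.1 and the inclusion $\Psi_M(R_M)\subset E_M$. It is $A$-invariant by Proposition 3.2. Let a component $\mathfrak t$ map to the component $\mathfrak s$ for $M$. Then $\mathrm{av}(1_{\mathfrak t})$ is $1_{\mathfrak s}$ divided by a power of $p$. The centralizer of inertia in $L_H$ is normal of $p$-power index in its centralizer in $\hat M$, so $n(\mathfrak t)\sim n(\mathfrak s)$. Proposition 3.2 now gives $\theta_L(1_{\mathfrak t})\sim n(\mathfrak t)^{-1}$.

Let $y\in E_G$, and let $f$ be the restriction of $\Psi_G^{-1}(y)$ to $Z^1(\mathcal W,H)$. By fact 2, $y$ restricts to an element $y_M\in E_M$. For $f'\in R(L_H)$, Lemma 3.1 gives
$$\theta_L(f|_{L_H}\cdot f')=\theta_M\big(y_M\cdot\Psi_M(\mathrm{av}f')\big)\in\Lambda .$$
By Theorem 4.1, $f$ is integral. This holds on every piece, so $y\in\Psi_G(R_G)$.

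It remains to prove the last sentence of Theorem B.

**Lemma 5.1.** *For every $\ell\neq p$, the Fargues–Scholze map sends $R_G$ into the Bernstein centre over $\Lambda$, and hence into $E_G$.*

*Proof.* This is proved in [FS, Chapter IX] when $\ell\nmid|\pi_1(\hat G)_{\rm tors}|$. In general, choose a maximal torus $T_G$ and embed $G$ in $G'=(G\times T_G)/Z(G)$. The centre of $G'$ is a torus, so the statement holds for $G'$.

Let $f\in R_G$, with pullback $f'\in R_{G'}$. Let $y$ and $y'$ be the corresponding elements of the Bernstein centres over $K$. An irreducible representation of $G'(F)$ restricts to a finite direct sum of irreducible representations of $G(F)$. By the compatibility in [FS, Theorem I.9.6] with maps inducing isomorphisms of adjoint groups, $y$ and $y'$ act on it by the same scalar.

Irreducible representations separate test functions, so $y$ and $y'$ agree on $C_c^\infty(G'(F),K)$. Thus $y$ preserves $C_c^\infty(G'(F),\Lambda)$. Restriction of functions maps this module onto $C_c^\infty(G(F),\Lambda)$, so $y$ preserves the latter. ∎

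## 6. Unitary and orthogonal groups

We first check (G1) and (G2) for all the groups in Theorem A. Their Levi subgroups are products of general linear groups and a smaller classical group. We use the correspondence of [A] and [Mo]. For $\mathrm{SO}_{2n}$ we use its refinement in [DHKZ, §1.3], due to Peng in the unramified case. This removes the ambiguity under the outer automorphism.

*Hypothesis (G1).* Each discrete packet has exactly one generic member [A, Mo, At]. For symplectic, unitary and odd orthogonal groups, the isomorphisms $\Psi_M$ and their compatibilities are established in [DHKM2].

For $\mathrm{SO}_{2n}$, take the Fargues–Scholze maps. A generic discrete series is supercuspidal exactly when its parameter is trivial on $\mathrm{SL}_2$ (Mœglin; see [X]). So generic cuspidal supports correspond bijectively to semisimple parameters, component by component. Both sides are normal varieties in characteristic zero, so $\Psi_M$ is an isomorphism. The required compatibilities follow from [FS, Theorem I.9.6], since a bounded parameter is determined by its semisimplification.

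*Hypothesis (G2).* The formal degree formula is proved in [HII] for general linear groups and in [ILM] for odd orthogonal groups. It is proved in [BP1] for unitary groups and in [BP2] for symplectic and even orthogonal groups. The formula for $j$ is Langlands' normalization of intertwining operators. It is due to Shahidi for general linear groups; for the other groups see [A, §2.3] and [Mo, §3.3].

For unitary and orthogonal groups, the $\Psi_M$ are the Fargues–Scholze maps, by [DHKZ, Theorem II] and [FS, Theorem I.9.6]. Theorem B therefore proves Theorem A for these groups. It also reproves the case of $\mathrm{GL}_n$.

## 7. Symplectic groups

Let $G=\mathrm{Sp}_{2n}$, $N=2n+1$ and $\hat G=\mathrm{SO}(V)=\mathrm{SO}_N$. The comparison in [DHKZ] does not cover this case, so we prove $\Psi_G(R_G)\subset E_G$ directly. The inclusions for Levi subgroups then follow by taking tensor products, and Theorem B completes the proof of Theorem A.

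### 7.1 Two sources of integral elements

By [HM] and [GK, Theorem 1.5], $\Psi_G$ maps the image of $R_{\mathrm{GL}_N}$ into $E_G$. The generic transfer used in [GK] agrees with Arthur's on cuspidal supports. One sees this by globalizing a generic supercuspidal representation and applying strong multiplicity one.

For $p$ odd there is one further element. Lift $\mathrm{Fr}$ and $s$ to $W_F^0$, and put $w_0=\mathrm{Fr}\,s\,\mathrm{Fr}^{-1}s^{-q}\in P_F$. The restriction of a parameter $\varphi$ to $P_F$ lifts uniquely to a homomorphism $\varphi'$ into $\mathrm{Spin}_N$. For any local lifts $\tilde x,\tilde\sigma$ of $\varphi(\mathrm{Fr}),\varphi(s)$, put
$$w_2=\tilde x\tilde\sigma\tilde x^{-1}\tilde\sigma^{-q}\varphi'(w_0)^{-1}\in\mu_2 .$$
This defines $w_2\in R_G$, the obstruction to lifting $\varphi$ to $\mathrm{Spin}_N$.

We claim that $\Psi_G(w_2)$ is the action of $-1\in G(F)$, so that it lies in $E_G$. Both are locally constant, so we may compare them at a parameter with finite image. There both equal the root number, by [De] and [La] respectively.

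It now suffices to prove the following.

**Proposition 7.1.** *On each piece, $R_G$ is generated by the image of $R_{\mathrm{GL}_N}$ if $\ell$ is odd. If $\ell=2$, it is generated by this image and $w_2$. In both cases the idempotent of the piece lies in the image.*

We use two results from invariant theory.

(i) If $\ell\nmid|\pi_1(\hat G)_{\rm tors}|$, then on any finite union of pieces $R_G$ is generated by invariant functions of finite tuples $(\varphi(\gamma_1),\dots,\varphi(\gamma_m))$ [FS, Theorem VIII.3.6]. This holds for any quasi-split group.

(ii) Over an algebraically closed field, the invariants of tuples in $\mathrm{Sp}_{2n}$ are generated by the coefficients of characteristic polynomials of words. The same holds for $\mathrm{SO}_{2n+1}$ in characteristic other than $2$ [Z1]. It also holds for $\prod\mathrm{GL}(V_i)$ acting on tuples of linear maps between the spaces $V_i$ and $V_i^*$; the words are then closed paths in the maps and their transposes [Z2].

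The statements in (ii) pass to $\Lambda$ by Nakayama's lemma. In the first two cases the invariants are finite over those of the general linear group [Co], and in the third they are graded. The third statement passes to tuples of isomorphisms if we also allow inverses in the words.

For odd $\ell$, Proposition 7.1 follows at once from (i) and (ii).

### 7.2 The prime $\ell=2$

Now $p$ is odd, so no nontrivial irreducible representation $\rho$ of $P_F$ is self-dual. On a given piece write
$$V=V_0\oplus\bigoplus_{\rho\neq1}\rho\otimes V_\rho,\qquad V_{\rho^\vee}=V_\rho^*,\qquad \dim V_0=2m+1.$$
The centralizer of $P_F$ is the connected group $\mathrm{SO}(V_0)\times H_1$, where $H_1=\prod_{\{\rho,\rho^\vee\}}\mathrm{GL}(V_\rho)$. So the piece is the full preimage of a piece for $\mathrm{GL}_N$.

We may assume that $\tilde\varphi$ acts on $V_0$ by a quadratic character. Then $\mathcal W$ acts trivially on $\mathrm{SO}(V_0)$, and the ring of the piece is $R(\mathrm{SO}(V_0))\otimes R(H_1)$.

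*The factor $R(H_1)$.* The centre of $H_1$ is a torus, so $H^2(\mathcal W,Z(H_1)(\Lambda))=0$. Hence the action on $H_1$ becomes pinned after twisting by a cocycle, and (i) applies. By (ii), $R(H_1)$ is generated by the characteristic polynomials on the $V_\rho$ of elements of $W_F^0$ that fix $\rho$. These functions extend to the piece for $\mathrm{GL}_N$.

*The factor $R(\mathrm{SO}(V_0))$.* We may assume $m\geq1$. Use §4 with $\mathsf H=\mathrm{Spin}_{2m+1}$ and $D=Z=\mu_2$. The function $w_2$ is $z$ times a unit of $R(H_1)$. So we must show that $z$ and the image of $R(\mathrm{GL}_{2m+1})$ generate $R(\mathrm{SO}_{2m+1})$.

We first claim that
$$(B_L\otimes K)\cap\mathcal R_L=B_L. \tag{6}$$
This extends an argument of Shotton used in [He, §5]. Over a closed point of $\mathrm{Spec}\,B_L$, choose a regular element $\sigma\in L(\overline{\mathbb F}_2)$. The map $L\to Q_L$ is smooth at $\sigma$, and each of its fibres has a single regular class [St1]. The order of $\sigma$ is prime to $q$, so $\sigma^q$ is regular and is therefore conjugate to $\sigma$. We obtain a point $(x,\sigma)$ of $X_L$.

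The map $L\times L\to L\times_{Q_L}L$ given by $(x,\sigma)\mapsto(\sigma,x\sigma x^{-1})$ is flat at this point. Indeed, its source and target are smooth there, and its fibre has the expected dimension. By base change, $X_L\to L\times_{Q_L}\mathrm{Spec}\,B_L$ is flat there, and hence so is $X_L\to\mathrm{Spec}\,B_L$. Thus an open subscheme of $X_L$ is faithfully flat over $B_L$. This gives (6).

Now let $f\in R(\mathrm{SO}_{2m+1})$, and let $u_\lambda a$ be a nonzero leading term of $f$, where we take $\kappa=1$. By (6), $a\in B_L$. By $\Delta$-invariance, $\lambda$ is a partition $(\lambda_1,\dots,\lambda_m)$, and $a$ is a polynomial in $z$ and the class functions of
$$L_H=\textstyle\prod_i\mathrm{GL}_{n_i}\times\mathrm{SO}_{2k+1}.$$

Put $\lambda'=(\lambda_1,\dots,\lambda_m,0,\dots,0)$, a weight of $\mathrm{GL}_{2m+1}$, and let $L'\supset L_H$ be its Levi. The class functions of $L_H$ are generated by the characteristic polynomials of the blocks and the inverse determinants. They all extend to class functions of $L'$. For the orthogonal block, divide the characteristic polynomial of the last block of $L'$ by those of the inverses of the other blocks. So $a=a'_0+za'_1$, with $a_0'$ and $a_1'$ class functions on $L'$.

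Lemma 4.6 and its proof apply verbatim to $\mathrm{GL}_{2m+1}$, with trivial action and $D=1$. Restrict
$$P_{\lambda'}[a'_0]+zP_{\lambda'}[a'_1]$$
to $\mathrm{SO}_{2m+1}$. A weight $\nu$ in the convex hull of the permutations of $\lambda'$ has nonnegative entries. Its restriction $(\nu_i-\nu_{2m+2-i})_{i\le m}$ therefore has Euclidean norm at most that of $\lambda$. The restriction is dominant of that norm only when $\nu=\lambda'$.

So the restricted function has degree at most $|\lambda|$, and $u_\lambda a$ is its only leading term of that norm. Subtract these functions from $f$ and induct on the degree, as in §4.5. This proves Proposition 7.1 and completes the proof of Theorem A. ∎

### 7.3 Proof of Corollary C

By Theorem A and [HM], the transfer is the restriction map $R_{\mathrm{GL}_N}\to R_G$. Here $\mathrm{GL}_N$ is taken over the quadratic extension in the unitary case. The three surjectivity statements follow from (i) and (ii).

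Now let $G=\mathrm{Sp}_{2n}$ and $\ell=2$. Over $\overline{\mathbb F}_2[a,b]/(a^2,b^2)$ take
$$\tilde x=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad\tilde\sigma=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
Then $\tilde x\tilde\sigma\tilde x^{-1}=(1+ab)\tilde\sigma^q$. This defines a tame parameter in $\mathrm{PGL}_2=\mathrm{SO}_3\subset\mathrm{SO}_N$ with $w_2=1+ab$.

On $\mathfrak{sl}_2$, both matrices fix the centre and act trivially on the quotient. So a cocharacter of $\mathrm{GL}_N$ contracts this parameter to the trivial one. Every element of $R_{\mathrm{GL}_N}$ therefore takes a value in $\overline{\mathbb F}_2$ on it. Hence $w_2$, which is the action of $-1$, is not in the image of the transfer. ∎
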